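# Nearly Tight Query Bounds for Weighted and Unweighted Stochastic Matching

Claude

*Autonomous unpublished manuscript*

## Abstract

Each edge of a known graph survives independently with probability $p$. How many edges per vertex must be queried, non-adaptively, to keep a $1-\varepsilon$ fraction of the expected maximum matching? We show that for all $p\le 1/2$ the answer is
$$\frac1{p\varepsilon}+\frac1{\varepsilon^2}$$
up to a factor $\varepsilon^{-o(1)}$. The upper bound loses only $O(\log^2(1/\varepsilon))$. It holds for general graphs with arbitrary edge weights and is achieved in polynomial time. For weighted graphs, the previous bound was at least exponential in $1/p$. The lower bound holds for unweighted bipartite graphs. The same methods show that the optimal menu size under independent vertex arrivals is $\varepsilon^{-2\pm o(1)}$, which disproves a conjecture of Ahmadian, Cohen and Roghani.

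## 1. Introduction

An instance of *stochastic matching* [Bl+] is a simple graph $G=(V,E)$ with weights $w_e\ge0$ and probabilities $p_e\ge p$. The realization $\mathcal G$ contains each edge $e$ independently with probability $p_e$. Write $\nu(\cdot)$ for the maximum weight of a matching, and let $\mathrm{OPT}=\mathbb E\,\nu(\mathcal G)$. A subgraph $H\subseteq G$, chosen without seeing $\mathcal G$, is an *$\varepsilon$-sparsifier* if
$$\mathbb E\,\nu(H\cap\mathcal G)\ge(1-\varepsilon)\,\mathrm{OPT}.$$
If $H$ is random, the expectation is also over $H$. The central question is how small the maximum degree of $H$ can be.

### Previous results

*Unweighted graphs.* Behnezhad, Derakhshan and Hajiaghayi [BDH] obtained $\varepsilon$-sparsifiers whose degree is quasipolynomial in $1/p$ for fixed $\varepsilon$. Azarmehr, Behnezhad, Ghafari and Rubinfeld [ABGR] made this polynomial. Behnezhad [B] recently proved the bound $O(\log(1/\varepsilon)/(p\varepsilon^4))$ and outlined an improvement to $O(1/(p\varepsilon^2)+1/\varepsilon^3)$.

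*Weighted graphs.* Behnezhad and Derakhshan [BD] obtained $\varepsilon$-sparsifiers with a degree bound at least exponential in $1/p$. With degree $\mathrm{poly}(1/p)$, the best approximation ratio was $0.681$, due to Derakhshan and Saneian [DS].

*Lower bounds.* The best lower bound was the following, which we use for small $p$.

**Fact 1** ([B, Appendix A]). For $p\le1/2$ and $\varepsilon\le1/16$, there is an unweighted bipartite graph with all $p_e=p$ whose $\varepsilon$-sparsifiers all have maximum degree $\Omega(1/(p\varepsilon))$.

The recent preprint [SM] also concerns stochastic matchings. Its text was not available to us, so this comparison does not cover it.

### New results

**Theorem 1.** For $p\in(0,1]$ and $\varepsilon\in(0,1/2)$, a randomized polynomial-time algorithm computes, for every weighted instance, an $\varepsilon$-sparsifier whose maximum degree is always
$$O\!\left(\Big(\frac1{p\varepsilon}+\frac1{\varepsilon^2}\Big)\log^2\frac1\varepsilon\right).$$

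For weighted graphs, this raises the ratio achievable with degree $O(1/p)$ from $0.681$ to $1-\varepsilon$, for any fixed $\varepsilon$. For unweighted graphs, it improves the best bound of [B] by a factor of almost $1/\varepsilon$ for every $p$. No further polynomial improvement is possible.

**Theorem 2.** There are absolute constants $C,\varepsilon_0>0$ with the following property. For all $p\le1/2$ and $\varepsilon\le\varepsilon_0$, there is an unweighted bipartite graph with all $p_e=p$ whose $\varepsilon$-sparsifiers all have maximum degree at least
$$\Big(\frac1{p\varepsilon}+\frac1{\varepsilon^2}\Big)\exp\!\Big(-C\sqrt{\log\tfrac1\varepsilon\,\log\log\tfrac1\varepsilon}\Big).$$

By averaging, the same bound applies to the worst-case degree of a random sparsifier.

Ahmadian, Cohen and Roghani [ACR] study a related unweighted bipartite model. Each online vertex independently draws a state from a known distribution, and the state determines its offline neighbours. The vertex sees only its own state and keeps a *menu* of at most $D$ of its edges. They show that $D=\exp\exp(O(\varepsilon^{-1}\log\frac1\varepsilon))$ preserves a $1-\varepsilon$ fraction of the expected maximum matching. They also show that $\Omega(1/\varepsilon)$ is necessary, and conjecture that $O(1/\varepsilon)$ suffices.

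**Theorem 3.** In the menu model, $D=O(\varepsilon^{-2}\log^2(1/\varepsilon))$ always suffices, and $D\ge\varepsilon^{-2+o(1)}$ is necessary in the worst case.

### Ideas and credit

As in [BFHR], we split the edges into crucial edges, which are all queried, and noncrucial edges, which are sampled. Earlier analyses fix a matching on the crucial edges and then complete it fractionally.

We instead add the sampled edges in continuous time and re-optimize at every moment, in the style of the interpolation method [BGT]. Vertex prices keep each vertex unmatched often enough to accommodate the edges still to come. It then suffices to estimate the gain from one new edge within a constant factor, because a constant can be absorbed into the sampling rate.

Section 2 proves that estimate. It uses the martingale and resampling argument of [B], and our prices play the role of the vertex offsets in [B]. The new step makes the correlations caused by light edges irrelevant to a heavy edge.

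The lower bound combines the private leaves of [B] with a sphere construction in the tradition of [Be, AMS]. Its new ingredient is that binomial fluctuations turn independent edge failures into shared random bits, on which a matching instance can compute.

## 2. The gain from inserting an edge

Let $F$ be a finite set of edges on $V$, with deterministic numbers $b_f\ge0$. Let $\Gamma$ be a random weighted graph in which the edges $f\in F$ have independent states. Each edge is either absent, or present with a real weight $c_f\le b_f$ drawn from a bounded distribution with a density.

Almost surely, no signed sum $\sum\pm c_f$ over a nonempty set of present edges vanishes. We call this *genericity*. In particular, the maximum-weight matching $M$ of $\Gamma$ is unique. It may be empty.

Let $U_v$ indicate that $v$ is unmatched by $M$, and put $a_v=\mathbb E\,U_v$. For a pair $e=uv$ of distinct vertices and $\pi>0$, define
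$$\gamma_e(\pi)=\mathbb E\big(\pi+\nu(\Gamma-u-v)-\nu(\Gamma)\big)_+ .$$
This is the expected gain from inserting an edge of weight $\pi$ between $u$ and $v$.

**Lemma 2 (Insertion lemma).** For every set $N$ of vertex pairs and all numbers $\pi_e>0$,
$$\sum_{e=uv\in N}\Big(\frac{\pi_e}{2}\,a_ua_v-\gamma_e(\pi_e)\Big)_+\le 4\,\mathbb E\sum_{f\in M}b_f .$$

*Proof.* Order $F$ as $f_1,f_2,\dots$ with $b_{f_1}\ge b_{f_2}\ge\cdots$. Let $\mathcal F_i$ be generated by the states of the first $i$ edges, and put
$$Z_i=\mathbb E[U\mid\mathcal F_i]-\mathbb E[U\mid\mathcal F_{i-1}]\in\mathbb R^V .$$

**Step 1: resampling one edge.** Resample the state of $f_i$, obtaining $M^{(i)}$ and $U^{(i)}$. A component of $M\triangle M^{(i)}$ that avoids $f_i$ could be switched in both matchings. Optimality of both would force a tie, contrary to genericity.

Hence $M\triangle M^{(i)}$ is empty, or is a single path or cycle through $f_i$. So $\|U-U^{(i)}\|_1\le2$, and $U=U^{(i)}$ unless $f_i\in M\cup M^{(i)}$. Since $Z_i=\mathbb E[U-U^{(i)}\mid\mathcal F_i]$, Jensen's inequality gives
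$$\mathbb E\|Z_i\|_1^2\le 8\Pr[f_i\in M].\tag{1}$$

**Step 2: resampling all light edges.** Fix $e=uv\in N$ and write $\pi=\pi_e$. Call $f$ *heavy* if $b_f>\pi/2$, and *light* otherwise. The heavy edges are $f_1,\dots,f_k$ for some $k\ge0$. Obtain $\Gamma'$ from $\Gamma$ by resampling all light edges, and let $M'$ be its optimal matching.

*Claim.* If $u$ is unmatched by $M$ and $v$ is unmatched by $M'$, then $\nu(\Gamma-u-v)\ge\nu(\Gamma)-\pi/2$.

If $v$ is unmatched by $M$, the claim is immediate. If $M$ matches $v$ by a light edge, delete that edge.

Otherwise, let $P$ be the maximal path of heavy edges of $M\triangle M'$ that starts at $v$, and let $x$ be its other end. The edges of $P$ are present in both graphs with the same weights. Put $\Delta=c(P\cap M)-c(P\cap M')$.

The last edge of $P$ belongs to one of the two matchings. If the other matching missed $x$, we could switch $P$ in both. That would give $\Delta=0$, contrary to genericity. So the other matching covers $x$ by an edge $f$, which is light because $P$ is maximal. In particular, $M$ covers every vertex of $P$, so $u$ is not on $P$. There are two cases.

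- Suppose $f\in M'$. Then $(M'-f)\triangle P$ is a matching of $\Gamma'$, so $\Delta\le\pi/2$. The matching $M\triangle P$ of $\Gamma$ avoids $u$ and $v$, and has weight $\nu(\Gamma)-\Delta$.
- Suppose $f\in M$. Then $M'\triangle P$ is a matching of $\Gamma'$, so $\Delta\le0$. The matching $(M-f)\triangle P$ of $\Gamma$ avoids $u$ and $v$, and has weight $\nu(\Gamma)-\Delta-c_f$.

In both cases the weight is at least $\nu(\Gamma)-\pi/2$. This proves the claim.

**Step 3: summing.** Given $\mathcal F_k$, the graphs $\Gamma$ and $\Gamma'$ are independent and identically distributed. The claim and orthogonality of martingale differences give
$$\gamma_e(\pi)\ge\frac\pi2\,\mathbb E\big[\mathbb E[U_u\mid\mathcal F_k]\,\mathbb E[U_v\mid\mathcal F_k]\big]
=\frac\pi2\Big(a_ua_v+\sum_{i\le k}\mathbb E[Z_{i,u}Z_{i,v}]\Big).$$
For $i\le k$ we have $\pi/2<b_{f_i}$. So the term of $e$ in the lemma is at most $\sum_i b_{f_i}\mathbb E|Z_{i,u}Z_{i,v}|$. Summing over unordered pairs and using (1) bounds the total by
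$$\frac12\sum_i b_{f_i}\,\mathbb E\|Z_i\|_1^2\le4\sum_i b_{f_i}\Pr[f_i\in M].\qquad\square$$

## 3. Proof of Theorem 1

Assume $W:=\max_e w_e>0$. Set
$$\delta=\frac{\varepsilon}{12},\qquad L=(1+\delta)\ln\Big(1+\frac1\delta\Big),\qquad K=\frac{2L}{p\delta},\qquad B=K+\frac{L}{\delta^2}.$$
Fix a deterministic maximum-weight matching algorithm. Let $M^*$ be its output on $\mathcal G$, and put $q_e=\Pr[e\in M^*]$.

The algorithm uses numbers $y_e$ satisfying
$$0\le y_e\le(1-\delta)q_e,\qquad \sum_e w_ey_e\ge(1-2\delta)\,\mathrm{OPT}.\tag{2}$$
The choice $y=(1-\delta)q$ works, and Section 3.3 finds a suitable $y$ efficiently. Note that $\sum_{e\ni v}y_e\le1-\delta$ for every vertex $v$.

### 3.1 The algorithm

For the current set $N\subseteq E$ of noncrucial edges, write
$$r_v=\sum_{e\in N,\,e\ni v}y_e,\qquad R_v=\delta+r_v,\qquad R_{uv}=\max(R_u,R_v).$$

1. Start with $N=E$ and $C=\emptyset$. While some $e\in N$ has $y_e>R_e/B$, move $e$ from $N$ to $C$ and update the values above.
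2. Sample each $e\in N$ independently with probability $x_e=\dfrac{2Ly_e}{p_e\,\delta R_e}$. Let $H_0$ consist of $C$ and the sampled edges.
3. Delete every sampled edge that has an endpoint with more than $6K+1$ sampled edges. Output the remaining graph $H$.

From now on, $N,C,r,R$ denote their values after Step 1. We have $x_e\le Ky_e/R_e\le K/B\le1$, so Step 2 is well defined.

**Lemma 3.** The maximum degree of $H$ is at most $B\ln(1/\delta)+6K+1$, and
$$\mathbb E\,\nu(H\cap\mathcal G)\ge\mathbb E\,\nu(H_0\cap\mathcal G)-\delta\,\mathrm{OPT}.$$

*Proof.* Moving an edge at $v$ into $C$ multiplies $R_v$ by at most $1-1/B$. Since $R_v$ stays in $[\delta,1]$, this happens at most $B\ln(1/\delta)$ times. Together with Step 3, this gives the degree bound.

The expected number of sampled edges at $v$ is at most $Kr_v/R_v\le K$. Given that $e$ is sampled, a Chernoff bound shows that it is deleted with probability at most $2\cdot2^{-6K}$. The probability that $e$ is sampled and survives is $x_ep_e\le2Ly_e/\delta^2$. So the expected total weight of deleted surviving edges is at most
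$$\frac{4L}{\delta^2}\,2^{-12L/\delta}\,\mathrm{OPT}\le\delta\,\mathrm{OPT}.\qquad\square$$

### 3.2 The interpolation

**Lemma 4.** $\ \mathbb E\,\nu(H_0\cap\mathcal G)\ge\sum_e w_ey_e-8\delta\,\mathrm{OPT}$.

*Proof.* For $t\in[0,1]$ and $e=uv\in N$, define
$$\alpha_v(t)=\delta+(1-t)r_v,\qquad \lambda_e(t)=\frac{2y_e}{\alpha_u(t)\alpha_v(t)},\qquad \rho_e(t)=\int_0^t\lambda_e(s)\,ds.$$
At time $t$, we will keep $v$ unmatched with probability at least $\alpha_v(t)$, and the edge $e$ will arrive at rate $\lambda_e(t)$.

Put $\ell(t)=(1+\delta)/(1+\delta-t)$, so that $\int_0^1\ell(t)\,dt=L$. For $r,s\in[0,1]$,
$$(\delta+sr)(1+\delta)-(\delta+s)(\delta+r)=\delta(1-r)(1-s)\ge0.$$
Taking $s=1-t$ gives $\alpha_v(t)\ge R_v/\ell(t)$. Use this at the endpoint of $e$ with larger $R$, and use $\alpha\ge\delta$ at the other endpoint. We obtain
$$\lambda_e(t)\le\frac{2y_e\,\ell(t)}{\delta R_e}\le\frac{2\ell(t)}{\delta B},\qquad \rho_e(1)\le x_ep_e.\tag{3}$$

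**The potential.** Let $\Gamma_t$ contain each $e\in C$ with probability $p_e$ and each $e\in N$ with probability $1-\exp(-\rho_e(t))$, all independently. By (3), $\Gamma_t$ can be coupled to lie inside $H_0\cap\mathcal G$.

Fix $\eta>0$, and let $\xi_e$ be independent and uniform on $[0,\eta]$. For prices $\theta\in[0,W]^V$, let $\Gamma_{t,\theta}$ be $\Gamma_t$ with weight $w_e-\xi_e-\theta_u-\theta_v$ on each edge $e=uv$. Define
$$J(t,\theta)=\mathbb E\,\nu(\Gamma_{t,\theta})+\sum_v\theta_v\big(1-\alpha_v(t)\big),\qquad \Phi(t)=\min_{\theta\in[0,W]^V}J(t,\theta).$$

The function $J$ is continuous. Its first term is a polynomial in the edge probabilities, with coefficients bounded uniformly in $\theta$. So $\partial_tJ$ exists and is uniformly bounded, and $\Phi$ is Lipschitz.

**The endpoints.** Taking $\theta=0$ gives
$$\Phi(1)\le\mathbb E\,\nu(H_0\cap\mathcal G).\tag{4}$$

At time $0$, identify $\Gamma_0$ with $C\cap\mathcal G$. Keep each edge $e\in M^*\cap C$ with probability $y_e/q_e$. The result is a matching of $\Gamma_0$ that contains each $e\in C$ with probability $y_e$. Hence
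$$\mathbb E\,\nu(\Gamma_{0,\theta})\ge\sum_{e=uv\in C}y_e(w_e-\eta-\theta_u-\theta_v).$$
Also, $1-\alpha_v(0)=1-\delta-r_v\ge\sum_{e\in C,\,e\ni v}y_e$. Therefore
$$\Phi(0)\ge\sum_{e\in C}y_e(w_e-\eta).\tag{5}$$

**The derivative.** Let $t\in(0,1)$ be a point where $\Phi$ is differentiable, and let $\theta$ be a minimizer at $t$. The function $J(\cdot,\theta)-\Phi$ is nonnegative and vanishes at $t$, so $\Phi'(t)=\partial_tJ(t,\theta)$.

Write $\Gamma=\Gamma_{t,\theta}$, and use the notation $M,a_v,\gamma_e$ of Section 2. We first show that
$$a_v\ge\alpha_v(t)\quad\text{for every }v.\tag{6}$$
If $\theta_v=W$, all edges at $v$ almost surely have negative weight, so $a_v=1$. If $\theta_v<W$, the right derivative of $J$ in $\theta_v$ is nonnegative. By uniqueness of $M$ and dominated convergence, that derivative equals $-(1-a_v)+(1-\alpha_v(t))$. This proves (6).

Let $\Gamma^{+e}$ be $\Gamma$ with $e$ forced to be present. The probability that $e\in N$ is present has derivative $\lambda_e(t)\Pr[e\text{ is absent}]$. Thus
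$$\Phi'(t)=\sum_{e=uv\in N}\Big(y_e(\theta_u+\theta_v)+\lambda_e(t)\,\mathbb E\big[\nu(\Gamma^{+e})-\nu(\Gamma)\big]\Big).\tag{7}$$

Put $\pi_e=w_e-\eta-\theta_u-\theta_v$. The expectation in (7) is always nonnegative, and it is at least $\gamma_e(\pi_e)$ when $\pi_e>0$. In that case, (6) gives
$$\lambda_e(t)\cdot\frac{\pi_e}{2}a_ua_v\ge y_e\pi_e.$$

Apply Lemma 2 to the edges of $N$ with $\pi_e>0$, taking $b_f=w_f$. Since $\Gamma_t$ can be coupled inside $\mathcal G$, we have $\mathbb E\sum_{f\in M}w_f\le\mathrm{OPT}$. Using the uniform bound on $\lambda_e$ in (3), we get
$$\begin{aligned}
\Phi'(t)&\ge\sum_{e=uv\in N}y_e\big(\theta_u+\theta_v+(\pi_e)_+\big)-\frac{2\ell(t)}{\delta B}\cdot4\,\mathrm{OPT}\\
&\ge\sum_{e\in N}y_e(w_e-\eta)-\frac{8\ell(t)}{\delta B}\,\mathrm{OPT}.
\end{aligned}$$
Integrate over $t$, combine with (4) and (5), and let $\eta\to0$. The error term is $8L\,\mathrm{OPT}/(\delta B)\le8\delta\,\mathrm{OPT}$. $\square$

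### 3.3 Running time and conclusion

Let $\zeta=\delta p/(2|E|)$. Simulate $O(\zeta^{-2}\log(|E|/\delta))$ independent copies of $M^*$. Let $\hat q_e$ be the fraction that contain $e$, and set $y_e=(1-\delta)(\hat q_e-\zeta)_+$.

We always have $\sum_{e\ni v}y_e\le1-\delta$, which is all that the degree bound of Lemma 3 needs. By Hoeffding's inequality, with probability at least $1-\delta$ we have $|\hat q_e-q_e|\le\zeta$ for all $e$. In that case (2) holds, because
$$2\zeta\sum_ew_e\le\delta pW\le\delta\,\mathrm{OPT}.$$

Lemmas 3 and 4 now give
$$\mathbb E\,\nu(H\cap\mathcal G)\ge(1-\delta)(1-11\delta)\,\mathrm{OPT}\ge(1-\varepsilon)\,\mathrm{OPT}.$$
The running time is polynomial in the input size, $1/p$ and $1/\varepsilon$. If $1/p$ or $1/\varepsilon$ exceeds $|V|$, we may simply output $G$. This proves Theorem 1. $\square$

## 4. Proof of Theorem 2

Notation in this section is independent of Sections 2 and 3. All weights are $1$, and all edges survive with probability $p\le1/2$.

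Fix an even integer $h\ge2$ and an integer $d\ge1$. Put
$$k=\binom h{h/2},\qquad n=k^d,\qquad \Lambda=2^h(2h)^d.$$

**Proposition 5.** There is an absolute constant $c\ge1$ such that the following holds for all such $p,h,d$. Some bipartite graph $G$ has the property that every $H\subseteq G$ of maximum degree at most $\Lambda^{-c}(n/p)^2$ satisfies
$$\mathbb E\,\nu(H\cap\mathcal G)<\big(1-\Lambda^{-c}p/n\big)\,\mathrm{OPT}.$$

The graph has three kinds of vertex classes. Fluctuations in the *hubs* select a uniformly random point $z\in[k]^d$. The *ports* then absorb all available vertices of the *terminal* class indexed by $u$, unless $u$ is close to $z$. Edges between terminal classes contribute substantially for every $z$, but each such edge is useful for at most one $z$.

### 4.1 Construction

Write $|\cdot|$ for the Euclidean norm of a vector. By pigeonhole, there is an integer $1\le r\le dk^2$ such that
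$$S=\{s\in[k]^d:|s|^2=r\}\quad\text{has size at least }n/(dk^2).$$
Let $\Omega=\{1-k,\dots,2k\}^d$, which has size $T=3^dn$. It contains $z+s$ and $z-s$ for all $z\in[k]^d$ and $s\in S$.

Set
$$m=4\big\lceil 300\cdot3^dd^2k^3/p\big\rceil,\qquad W=8Tdk^3m,\qquad K=\big\lceil(4C_0dhW)^2\big\rceil.$$
Here $C_0$ is an absolute constant such that, for all $j\ge1$ and $\beta\in[1/4,1/2]$, every point probability of $\mathrm{Bin}(j,\beta)$ is at most $C_0/\sqrt j$.

The graph consists of *core* vertices and private leaves attached to some of them. A core vertex is *live* if none of its leaf edges survives, and *dead* otherwise. With $j$ leaves, it is live with probability $(1-p)^j$. Since $p\le1/2$, we can realize live probabilities
$$\beta\in[1/4,1/2]\qquad\text{and}\qquad a\in\big[p/(2n),\,p/n\big].$$

Call the two sides $\mathsf L$ and $\mathsf R$, and write $\bar\sigma$ for the side opposite to $\sigma$. List the $h/2$-element subsets of $[h]$ as $I^{\mathsf L}_1,\dots,I^{\mathsf L}_k$, and put $I^{\mathsf R}_t=[h]\setminus I^{\mathsf L}_t$. For each side $\sigma$, the core has the following classes.

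| Class | Indices | Side | Size | Live probability |
|---|---|---|---|---|
| Hub class $A^\sigma_{ij}$ | $i\in[d],\ j\in[h]$ | $\sigma$ | $K$ | $\beta$ |
| Terminal class $T^\sigma_u$ | $u\in\Omega$ | $\sigma$ | $\lfloor m(r+\frac12)/a\rfloor$ | $a$ |
| Port class $P^\sigma_{u,i,t}$ | $u\in\Omega,\ i\in[d],\ t\in[k]$ | $\bar\sigma$ | $m(u_i-t)^2$ | $1$ |

Join the following pairs of classes by complete bipartite graphs:

- $A^{\mathsf L}_{ij}$ and $A^{\mathsf R}_{ij}$. Together they form *hub* $(i,j)$.
- $P^\sigma_{u,i,t}$ and $T^\sigma_u$.
- $P^\sigma_{u,i,t}$ and $A^\sigma_{ij}$, for each $j\in I^\sigma_t$.
- $T^{\mathsf L}_u$ and $T^{\mathsf R}_v$, whenever $|u-v|^2=4r$. These are the *test edges*, and their *midpoint* is $(u+v)/2$.

Since $(u_i-t)^2\le4k^2$, there are at most $W$ port vertices. We have $m\le\Lambda^{O(1)}/p$ and $W\le\Lambda^{O(1)}n/p$. Every edge meets the core, so
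$$\mathrm{OPT}\le 2dhK+W+2Tm(r+1)/a\le\Lambda^{O(1)}(n/p)^2.\tag{8}$$

Let $\mathcal G^\circ$ be the subgraph of $\mathcal G$ induced by the live core vertices. Dead vertices can be matched to their own leaves, and they cover every surviving edge outside $\mathcal G^\circ$. So for every $H$,
$$\nu(\mathcal G)-\nu(H\cap\mathcal G)\ge\nu(\mathcal G^\circ)-\nu(H\cap\mathcal G^\circ)\ge0.\tag{9}$$

### 4.2 Two good events

Say that a hub is *short on side $\sigma$* if that side has at least $W$ fewer live vertices than the other side.

Let $\mathcal A$ be the event that there is $z\in[k]^d$ such that, for all $i$, all $\sigma$ and all $j\in I^\sigma_{z_i}$, hub $(i,j)$ is short on side $\sigma$. Such a $z$ is unique.

A given hub is short on neither side with probability at most $2WC_0/\sqrt K\le1/(2dh)$. So with probability at least $1/2$, every hub has a short side. Conditioned on this, the short sides are independent and uniform, by symmetry. Therefore
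$$\Pr[\mathcal A]\ge\tfrac12(k/2^h)^d\ge\tfrac12(h+1)^{-d},\tag{10}$$
and, given $\mathcal A$, the point $z$ is uniform on $[k]^d$.

Let $\mathcal T$ be the event that every terminal class has between $m(r+\frac14)$ and $m(r+1)$ live vertices. Each live count is binomial, with mean between $m(r+\frac12)-1$ and $m(r+\frac12)$. A Chernoff bound for a deviation of $m/8$ gives
$$\Pr[\mathcal T]\ge1-4T\exp\big(-m/(384r)\big)\ge\tfrac12 .$$
The last step uses $r\le dk^2$ and $\ln(8T)\le3dk$.

The event $\mathcal A$ and the point $z$ depend only on the leaf edges at hub vertices. The event $\mathcal T$ depends only on the leaf edges at terminals.

### 4.3 A cover and a matching

Fix the states of all leaf edges so that $\mathcal A$ and $\mathcal T$ hold. In this subsection, each class is restricted to its live vertices.

Call the port class $P^\sigma_{u,i,t}$ *selected* if $t=z_i$. Put $P^\sigma_u=\bigcup_iP^\sigma_{u,i,z_i}$. This set has size $m|u-z|^2$. By $\mathcal T$:

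- if $|u-z|^2\le r$, then $T^\sigma_u$ has at least $m/4$ more vertices than $P^\sigma_u$;
- otherwise $|u-z|^2\ge r+1$, and $T^\sigma_u$ is no larger than $P^\sigma_u$.

Let $X$ be the union of the following disjoint parts:

(a) the short side of each hub;

(b) each unselected port class;

(c) for each $\sigma$ and $u$, the set $P^\sigma_u$ if $|u-z|^2\le r$, and the set $T^\sigma_u$ otherwise.

Let $Y$ be the number of test edges of $H\cap\mathcal G^\circ$ with midpoint $z$.

**Lemma 6.** $\ \nu(H\cap\mathcal G^\circ)\le|X|+Y$.

*Proof.* The parts (a) cover the edges inside hubs. The hub classes adjacent to a selected port are all short sides, so (a) and (b) cover the edges between ports and hubs. The parts (b) and (c) cover the edges between ports and terminals.

A test edge between $T^{\mathsf L}_u$ and $T^{\mathsf R}_v$ is uncovered only if $|u-z|^2\le r$ and $|v-z|^2\le r$. In that case
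$$|u+v-2z|^2=2|u-z|^2+2|v-z|^2-|u-v|^2\le0,$$
so its midpoint is $z$. $\square$

**Lemma 7.** Conditioned on the leaf edges, $\ \mathbb E\,\nu(\mathcal G^\circ)\ge|X|+m|S|/8$.

*Proof.* A *block* is a pair of equally large sets of live vertices that are completely joined in $G$. We construct vertex-disjoint blocks.

First, pair the short side of each hub with a subset of its other side. At least $W$ vertices of that other side remain.

Next, take an unselected class $P^\sigma_{u,i,t}$. Since $t\ne z_i$, there is $j\in I^\sigma_t\setminus I^\sigma_{z_i}$. Hub $(i,j)$ is short on side $\bar\sigma$, so we can pair the port class with remaining vertices of $A^\sigma_{ij}$. These never run out, because there are at most $W$ port vertices in total.

Then, for each $\sigma$ and $u$, pair the part chosen in (c) with a subset of the other one of $P^\sigma_u$ and $T^\sigma_u$.

Finally, for each $s\in S$, the classes $T^{\mathsf L}_{z+s}$ and $T^{\mathsf R}_{z-s}$ are joined by test edges, and each has at least $m/4$ unused vertices. Form a block with $m/4$ vertices on each side.

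The blocks have $|X|+m|S|/4$ vertices on each side in total. Their number is at most $dh+2Tdk+2T+|S|\le6Tdk$. They are determined by the leaf edges, so their own edges still survive independently with probability $p$.

In each block, match the left vertices greedily in order. The $j$-th vertex from the end has at least $j$ unmatched candidates. So the expected number of unmatched left vertices in a block is at most $\sum_{j\ge1}(1-p)^j\le1/p$. The total expected loss is at most $6Tdk/p$. This is at most $m|S|/8$, by the choice of $m$ and the bound $T/|S|\le3^ddk^2$. $\square$

### 4.4 Proof of Proposition 5

Let $H$ have maximum degree at most $D$. Then $H$ has at most $D\cdot Tm(r+1)/a$ test edges.

Condition on $\mathcal A$. A fixed test edge survives with probability $p$, has two live ends with probability $a^2$, and has midpoint $z$ with probability at most $1/n$. These three events are independent. So
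$$\mathbb E[Y\mid\mathcal A]\le\frac{DTm(r+1)}{a}\cdot\frac{pa^2}{n}\le\frac{3^dDm(r+1)p^2}{n}.\tag{11}$$
This is at most $m|S|/32$ whenever
$$D\le\frac{n|S|}{32\cdot3^d(r+1)p^2},$$
and the right-hand side is at least $\Lambda^{-O(1)}(n/p)^2$.

For such $D$, restrict (9) to the event $\mathcal A\cap\mathcal T$. Lemmas 6 and 7, together with (10), give
$$\mathrm{OPT}-\mathbb E\,\nu(H\cap\mathcal G)\ge\Pr[\mathcal A]\Big(\frac{m|S|}{16}-\mathbb E[Y\mid\mathcal A]\Big)\ge\Lambda^{-O(1)}\frac np .$$
Dividing by the bound (8) proves the proposition. $\square$

### 4.5 Choice of parameters

Let $\kappa=\ln(1/\varepsilon)$ and $h=2\lceil\sqrt{\kappa\ln\kappa}\,\rceil$. Since $k\ge2^{h/2}$, every $d$ with $k^d\le1/\varepsilon$ is $O(\sqrt{\kappa/\ln\kappa})$. So there is a number
$$Q=\exp\big(O(\sqrt{\kappa\ln\kappa})\big)$$
with $k\le Q$, and with $\Lambda^c\le Q$ for all such $d$.

Suppose $p\ge\varepsilon Q^2$. Take the largest $d\ge1$ with $k^d\le p/(\varepsilon Q)$. Then $\Lambda^{-c}p/n\ge\varepsilon$ and $n/p\ge1/(\varepsilon Q^2)$. By Proposition 5, every $\varepsilon$-sparsifier has maximum degree greater than $\varepsilon^{-2}Q^{-5}$. In this case $1/(p\varepsilon)\le\varepsilon^{-2}$, so the bound of Theorem 2 follows.

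Suppose instead that $p<\varepsilon Q^2$. Then $1/(p\varepsilon)>\varepsilon^{-2}Q^{-2}$, and the bound follows from Fact 1. This proves Theorem 2. $\square$

## 5. Proof of Theorem 3

### Lower bound

Take the graph of Section 4 with $p=1/2$. Regard the left vertices as online, and let the state of a left vertex be its neighbourhood in $\mathcal G$. These states are independent. Let $H\subseteq\mathcal G$ be the union of the menus.

The only step of Section 4 that used independence of $H$ from $\mathcal G$ was (11). A left terminal is live with probability $a$. Its state and menu are independent of $\mathcal A$, of $z$, and of which right terminals are live. So, given $\mathcal A$ and that terminal's state and menu, each of its at most $D$ retained test edges has a live right end and midpoint $z$ with probability at most $a/n$.

Thus (11) holds with an extra factor $1/p=2$. For small $\varepsilon$ the first case of Section 4.5 applies, and it gives $D\ge\varepsilon^{-2+o(1)}$.

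### Upper bound

We follow Section 3, with unit weights, $p=p_e=1$ and $\delta=\varepsilon/34$.

**The menus.** Let $u$ range over pairs consisting of an online vertex and one of its states, and let $\omega_u>0$ be the probability that $u$ occurs. For an offline neighbour $v$ of $u$, put
$$y_{uv}=(1-\delta)\Pr[M^*\text{ matches }u\text{ to }v\mid u\text{ occurs}].$$
Define
$$r_u=\sum_{v:\,uv\in N}y_{uv},\qquad r_v=\sum_{u:\,uv\in N}\omega_uy_{uv},\qquad R_{uv}=R_u=\delta+r_u.$$
Run the algorithm of Section 3.1, applying Step 3 only at the states $u$. The menu of $u$ is its set of retained edges.

The proof of Lemma 3 bounds each menu by $B\ln(1/\delta)+6K+1=O(\varepsilon^{-2}\log^2(1/\varepsilon))$. Since $\sum_{uv}\omega_uy_{uv}=(1-\delta)\mathrm{OPT}$, it also bounds the loss in Step 3 by $\delta\,\mathrm{OPT}$.

**The potential.** Define $\alpha,\lambda,\rho$ as before. Then (3) holds, because $\alpha_u\ge R_u/\ell$ and $\alpha_v\ge\delta$. In $\Gamma_t$, each occurring state has all its crucial edges, and has each noncrucial edge $e$ independently with probability $1-\exp(-\rho_e(t))$. Give prices to states and to offline vertices, and put
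$$J(t,\theta)=\mathbb E\,\nu(\Gamma_{t,\theta})+\sum_u\omega_u\theta_u(1-\alpha_u(t))+\sum_v\theta_v(1-\alpha_v(t)).$$
Inequality (4) is unchanged, and (5) holds with $\omega_uy_{uv}$ in place of $y_e$.

Let $U_u$ indicate that $u$ occurs and is unmatched. At a minimizer $\theta$, the proof of (6) gives $\mathbb E\,U_u\ge\omega_u\alpha_u$ and $\mathbb E\,U_v\ge\alpha_v$. Forcing $e=uv$ to be present whenever $u$ occurs therefore gains, in expectation, at least
$$(\pi_e)_+\,\mathbb E[U_uU_v]\ge(\pi_e)_+\,\omega_u\alpha_u\alpha_v-|\mathrm{Cov}(U_u,U_v)|.\tag{12}$$

**The covariances.** Expose the online vertices one at a time, each with its state, edges and noise. Let $Z_i$ be the martingale differences of $U$.

As in Step 1 of Lemma 2, resampling online vertex $i$ changes the optimal matching by at most one path or cycle, which passes through $i$. So at most four state coordinates of $U$ change: two at the ends of the path, and two belonging to $i$. At most two offline coordinates change, and only if $i$ is matched before or after resampling. Hence
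$$\sum_{u,v}|\mathrm{Cov}(U_u,U_v)|\le\sum_i\mathbb E\big[\|Z_i^{\rm state}\|_1\,\|Z_i^{\rm offline}\|_1\big]\le16\sum_i\Pr[i\text{ is matched}]\le16\,\mathrm{OPT}.$$

**Conclusion.** In (7), the price term now has coefficient $\omega_uy_{uv}$. Using (12) in place of Lemma 2 gives
$$\Phi'(t)\ge\sum_{uv\in N}\omega_uy_{uv}(1-\eta)-\frac{32\,\ell(t)}{\delta B}\,\mathrm{OPT}.$$
Integrating, letting $\eta\to0$ and subtracting the loss in Step 3 shows that the menus retain at least $(1-34\delta)\mathrm{OPT}=(1-\varepsilon)\mathrm{OPT}$. $\square$

## References

[ABGR] A. Azarmehr, S. Behnezhad, A. Ghafari, R. Rubinfeld. Stochastic matching via in-n-out local computation algorithms. STOC 2025.

[ACR] S. Ahmadian, E. Cohen, M. Roghani. Locally sparsified, globally near-optimal: matching under independent vertex arrivals. arXiv:2609.27161, 2026.

[AMS] N. Alon, A. Moitra, B. Sudakov. Nearly complete graphs decomposable into large induced matchings and their applications. STOC 2012.

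[B] S. Behnezhad. Stochastic matching with polynomial degree. arXiv:2611.03367, 2026.

[BD] S. Behnezhad, M. Derakhshan. Stochastic weighted matching: $(1-\varepsilon)$ approximation. FOCS 2020.

[BDH] S. Behnezhad, M. Derakhshan, M. Hajiaghayi. Stochastic matching with few queries: $(1-\varepsilon)$ approximation. STOC 2020.

[Be] F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. Proc. Natl. Acad. Sci. USA 32, 1946.

[BFHR] S. Behnezhad, A. Farhadi, M. Hajiaghayi, N. Reyhani. Stochastic matching with few queries: new algorithms and tools. SODA 2019.

[BGT] M. Bayati, D. Gamarnik, P. Tetali. Combinatorial approach to the interpolation method and scaling limits in sparse random graphs. STOC 2010.

[Bl+] A. Blum, J. Dickerson, N. Haghtalab, A. Procaccia, T. Sandholm, A. Sharma. Ignorance is almost bliss: near-optimal stochastic matching with few queries. EC 2015.

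[DS] M. Derakhshan, M. Saneian. Query efficient weighted stochastic matching. ICALP 2025.

[SM] Stochastic matchings and maximality. arXiv:2612.09257, 2026.
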